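\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Parallel spinors and the global Torelli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

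\begin{document}

\begin{abstract}
We show that the global Torelli theorem fails for both exceptional holonomy groups, even on a single connected component of the Teichm\"uller space. In dimension 7 we find a component in which a generic structure with holonomy $\rG_2$ is cohomologous to infinitely many others, all of different volumes; adding the class of the dual 4-form does not restore injectivity. In dimension 8 we find two cohomologous structures with holonomy $\Spin(7)$ which can be deformed into each other, but are not related by any diffeomorphism acting trivially on cohomology.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

In 1996 Joyce constructed the first compact Riemannian manifolds with holonomy $\rG_2$ and $\Spin(7)$, see \cite{J96a,J96b}. These metrics are Ricci-flat and carry a parallel spinor, which is encoded by a closed 3-form $\Psi$ in dimension 7 and by a closed 4-form $\Omega$ in dimension 8. In the same papers he proved a local Torelli theorem: up to isotopy, a small deformation of a parallel structure is determined by the de Rham class of this form.

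If the spinor is only required to be harmonic and of unit length, one obtains the \emph{spin-harmonic} structures of Bazzoni, Mart\'in-Merch\'an and Mu\~noz \cite{BMM}. They include the closed $\rG_2$ structures, and in dimension 8 they are the balanced $\Spin(7)$ structures. As those authors observe, the balanced condition is not cohomological. Cohomology does control the parallel structures locally, and the basic classification question is whether it does so globally. Let $\cT(M)$ be the \emph{Teichm\"uller space} of parallel structures on $M$ modulo isotopy, and consider the \emph{period maps}
\[
\pi(\Psi)=[\Psi]\in H^3(M;\RR),\qquad \pi(\Omega)=[\Omega]\in H^4(M;\RR).
\]
A global Torelli theorem would say that $\pi$ is injective on each connected component of $\cT(M)$.

Global Torelli theorems hold for K3 surfaces (see \cite{Huy}) and, in a suitable form, for hyperk\"ahler manifolds \cite{V13}. For Calabi--Yau threefolds there are algebro-geometric counterexamples \cite{Sz,OR}. Little is known about the global structure of $\cT(M)$ for the exceptional groups. Moduli spaces of $\rG_2$ structures may be disconnected \cite{CGN}, incomplete \cite{Lan} and non-aspherical \cite{CGH}, and the analogy with K\"ahler geometry is known to break down for formality \cite{MM,Baz}. To our knowledge, the injectivity of $\pi$ on a component has remained undecided both for holonomy $\rG_2$ and for holonomy $\Spin(7)$.

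Our first aim is to show that it fails for $\rG_2$, and that it fails at almost every point. Theorem \ref{thm:G2} provides a compact simply connected 7-manifold $M$ and a component $\cT_0$ of $\cT(M)$ with the following property: \emph{for every $\Psi\in\cT_0$ outside a countable union of hypersurfaces, the structures in $\cT_0$ which are cohomologous to $\Psi$ have volumes dense in an interval}. Thus one cohomology class contains infinitely many non-isometric structures with holonomy $\rG_2$, all of them deformations of each other. One may hope to repair this by recording $[\star\Psi]$ as well. The same theorem shows that the map $\Psi\mapsto([\Psi],[\star\Psi])$ also has infinite fibers in $\cT_0$.

Our second aim is the case of $\Spin(7)$. Theorem \ref{thm:Spin7} provides a compact simply connected 8-manifold with \emph{two structures of holonomy $\Spin(7)$ which lie in the same component and in the same cohomology class, but are not related by any diffeomorphism acting trivially on $H^4$}.

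Both results come from monodromy. Parallel structures can be assembled from Calabi--Yau pieces, and we move one piece around its discriminant. In dimension 7 a cusp produces a copy of $\SL(2,\ZZ)$ which preserves $\cT_0$ and acts on a plane in $H^3(M;\RR)$ with dense orbits. Since $\pi$ is open, the periods must repeat. In dimension 8 a node produces a reflection. Every path from a structure to its reflected copy crosses the mirror, and at a suitable crossing point the reflection is not induced by an isometry. Following \cite{BMM}, we pass to dimension 8 by multiplying with a circle, so that a single perturbation result serves both cases.

The manifolds themselves are not new: they are due to Kovalev \cite{Kov} and Joyce \cite{J99}. The perturbation argument is Joyce's, and we only keep track of parameters; for $\rG_2$ structures, gluing in families has been studied in \cite{Nor,CGH}. Nodal degenerations of twisted connected sums appear in \cite{Chen}, and dense monodromy orbits were exploited in hyperk\"ahler geometry by Verbitsky \cite{V15}.

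Section \ref{sec:2} collects the facts we need on parallel structures and on vanishing cycles. Section \ref{sec:3} contains the perturbation result, and Section \ref{sec:4} gives conditions on the monodromy which force the periods to repeat. We verify these conditions in dimension 7 in Section \ref{sec:5}, and in dimension 8 in Section \ref{sec:6}.

\section{Preliminaries}\label{sec:2}

The facts on special holonomy in this section can be found in \cite[Chapters 10 and 11]{J00}. Manifolds are connected and oriented, structures are compatible with the orientation, and diffeomorphisms preserve it.

\subsection{\texorpdfstring{$\Spin(7)$}{Spin(7)} structures}

A $\Spin(7)$ structure on an 8-manifold $X$ is a 4-form $\Omega$ which is pointwise equivalent to the Cayley form. It determines a metric, and $|\nabla\Omega|\le C|d\Omega|$ for a universal constant $C$. Hence $\Omega$ is parallel if and only if it is closed. If $X$ is compact and simply connected, a parallel structure has holonomy $\Spin(7)$ if and only if $\hat A(X)=1$.

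The forms equivalent to the Cayley form make up a submanifold of $\Lambda^4(\RR^8)^*$, whose tangent space at $\Omega$ contains the space $\Lambda^4_-$ of anti-self-dual forms. There is a smooth $\mathrm{GL}_+(8,\RR)$-equivariant retraction $\Pi$ of a neighborhood onto this submanifold. For small $\eta\in\Lambda^4_-$ we write
\begin{equation}\label{eq:Q}
\Pi(\Omega+\eta)=\Omega+\eta-Q(\eta);
\end{equation}
then $Q$ is a smooth $\Spin(7)$-equivariant map which vanishes to second order at $0$.

A Calabi--Yau structure $(\omega,\Theta)$ in complex dimension 4, normalized by $3\,\Theta\wedge\overline\Theta=2\,\omega^4$, gives the parallel structure $\Omega=\frac12\omega^2+\re\Theta$, with the complex orientation.

\subsection{\texorpdfstring{$\rG_2$}{G2} structures}

A $\rG_2$ structure $\Psi$ on a 7-manifold $M$ is parallel if and only if $d\Psi=0$ and $d{\star\Psi}=0$. If $M$ is compact and simply connected, the holonomy is then $\rG_2$. A Calabi--Yau structure $(\omega,\Theta)$ on a threefold $V$, normalized by $2\,\omega^3=3\re\Theta\wedge\im\Theta$, gives a parallel structure on $S^1\times V$:
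\begin{equation}\label{eq:product}
\Psi=d\vartheta\wedge\omega+\re\Theta,\qquad \star\Psi=\tfrac12\omega^2-d\vartheta\wedge\im\Theta .
\end{equation}
In turn, $\Omega=d\tau\wedge\Psi+\star\Psi$ is a $\Spin(7)$ structure on $S^1\times M$. All angular coordinates have period $2\pi$. We shall use the following converse.

\begin{lemma}\label{lem:circle}
Let $M$ be compact, and let $\Omega$ be a parallel $\Spin(7)$ structure on $S^1\times M$ which is invariant under rotations. Put $R=\partial_\tau/|\partial_\tau|$. Then $\Psi=i(R)\Omega$ descends to a parallel $\rG_2$ structure on $M$, and $\star\Psi=\Omega-R^\flat\wedge\Psi$.
\end{lemma}

\begin{proof}
The metric is Ricci-flat, so the Killing field $\partial_\tau$ is parallel by Bochner's theorem. Hence $S^1\times M$ is locally the Riemannian product of a line with the orbit space $M$. The stabilizer of $R$ in $\Spin(7)$ is $\rG_2$, and the two forms in the statement are the corresponding parallel forms on $R^\perp$.
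\end{proof}

\subsection{Teichm\"uller spaces}

For a compact manifold $M$ of dimension 7 or 8, we denote by $\cT(M)$ the quotient of the space of parallel structures, with the $C^\infty$ topology, by the identity component of the diffeomorphism group. We use the same letter for a structure and for its class in $\cT(M)$.

\begin{theorem}[{\cite[Sections 10.4 and 10.7]{J00}, \cite{Hit}}]\label{thm:local}
The space $\cT(M)$ is a smooth manifold. Suppose that $M$ is simply connected.
\begin{enumerate}
\item In dimension 7, $\pi$ is a local diffeomorphism to $H^3(M;\RR)$. In the affine coordinates given by $\pi$, the Hessian of the volume function is non-degenerate of signature $(1,b_3(M)-1)$.
\item In dimension 8, $\pi$ is an immersion. At a structure $\Omega$ with holonomy $\Spin(7)$, the image of its differential is $\RR[\Omega]\oplus H^4_-$, where $H^4_-$ consists of the classes of anti-self-dual harmonic forms.
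\end{enumerate}
\end{theorem}

Diffeomorphisms act on $\cT(M)$ by pull-back. This action is smooth, because it covers a linear action on cohomology. When $M$ is simply connected, Bochner's theorem shows that the isometry group of a parallel structure is finite.

Consider a smooth fiber bundle with fiber $M$ over a connected base, with a continuous family of parallel structures on its fibers. Trivializing the bundle along paths from the base point, we obtain points of $\cT(M)$ which all lie in one component $\cT_0$. In particular, \emph{the monodromy diffeomorphisms of the bundle preserve $\cT_0$}.

\subsection{Vanishing cycles}\label{subsec:PL}

We refer to \cite{AGV} for the following facts. The Milnor fiber of a node in complex dimension $m$ retracts onto a sphere $\delta$ of dimension $m$. The monodromy can be chosen to be the identity near the boundary, and it changes a relative $m$-cycle $c$ by $\pm(c\cdot\delta)\delta$. For $m=3$ we have $\delta\cdot\delta=0$. For $m=4$ we have $\delta\cdot\delta=2$, and the formula reads $c\mapsto c-(c\cdot\delta)\delta$.

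We also need the miniversal deformation of the threefold singularity $A_2$,
\begin{equation}\label{eq:A2}
y^2+uv=x^3+s_1x+s_2,
\end{equation}
whose discriminant is $\Sigma=\{4s_1^3+27s_2^2=0\}$. The third homology group of its Milnor fiber has a basis of vanishing cycles $\delta_1,\delta_2$ with $\delta_1\cdot\delta_2=\pm1$. They are fibered in 2-spheres over arcs in the $x$-plane joining consecutive roots of the cubic. There are two loops in the complement of $\Sigma$ whose monodromies are given by the above formula, with $\delta=\delta_1$ and $\delta=\delta_2$ respectively.

\section{Families of parallel \texorpdfstring{$\Spin(7)$}{Spin(7)} structures}\label{sec:3}

The existence statement below is a rescaled form of \cite[Theorem 13.6.1]{J00}. We go through Joyce's argument because we need its last assertion.

\begin{proposition}\label{prop:perturb}
Given $\mu,\nu>0$, there are $\e_0,K>0$ with the following property. Let $\Omega$ be a $\Spin(7)$ structure on a compact manifold $X$, with injectivity radius at least $\mu$ and curvature bounded by $\nu$. Let $\xi$ be a 4-form such that
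\[
d\Omega+d\xi=0,\qquad \e:=\|\xi\|_{L^2}+\|d\xi\|_{L^{10}}\le\e_0 .
\]
Then there is a parallel structure $\widetilde\Omega$ with $\|\widetilde\Omega-\Omega\|_{C^0}\le K\e$. Moreover, the assignment $(\Omega,\xi)\mapsto\widetilde\Omega$ commutes with diffeomorphisms and is continuous in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
The constants $C$ in this proof depend only on $\mu$ and $\nu$. By \eqref{eq:Q}, it suffices to find a small anti-self-dual form $\eta$ with
\begin{equation}\label{eq:eta}
d\eta=d\xi+dQ(\eta),
\end{equation}
and to put $\widetilde\Omega=\Pi(\Omega+\eta)$.

We work in the Banach space of anti-self-dual forms of class $L^{10}_1$, with norm $\|\eta\|=\|\eta\|_{L^2}+\|\nabla\eta\|_{L^{10}}$. On such forms $|d^*\eta|=|d\eta|$. The bounds on the geometry give harmonic coordinates with uniform $C^{1,\alpha}$ control on balls of a fixed radius. On each ball we apply the interior estimate for $d+d^*$ and the embedding $L^{10}_1\subset C^{0,1/5}$. Adding tenth powers over a cover with bounded overlaps, we get
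\begin{equation}\label{eq:elliptic}
\|\eta\|_{C^0}+\|\nabla\eta\|_{L^{10}}\le C\left(\|\eta\|_{L^2}+\|d\eta\|_{L^{10}}\right).
\end{equation}

For a 4-form $\beta$, let $\beta'$ be its coexact part and put $L\beta=\beta'-\star\beta'$. This form is anti-self-dual. Since $\star\beta'$ is exact, $dL\beta=d\beta$ and $\|L\beta\|_{L^2}\le\sqrt2\,\|\beta\|_{L^2}$. Hence \eqref{eq:elliptic} gives
\[
\|L\beta\|\le C\left(\|\beta\|_{L^2}+\|d\beta\|_{L^{10}}\right),
\]
and every fixed point of $N(\eta)=L(\xi+Q(\eta))$ solves \eqref{eq:eta}.

Let $\eta,\eta'$ be small and put $\zeta=\eta-\eta'$. Since $Q$ vanishes to second order and $|\nabla\Omega|\le C|d\xi|$, we have pointwise
\begin{align*}
|Q(\eta)-Q(\eta')|&\le C|\zeta|(|\eta|+|\eta'|),\\
|dQ(\eta)-dQ(\eta')|&\le C(|\eta|+|\eta'|)(|\nabla\zeta|+|\zeta||d\xi|)+C|\zeta|(|\nabla\eta|+|\nabla\eta'|).
\end{align*}
The norm $\|\cdot\|$ controls the $C^0$ norm by \eqref{eq:elliptic}. Therefore, for $\e\le1$,
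\[
\|N(0)\|\le C\e,\qquad \|N(\eta)-N(\eta')\|\le C(\|\eta\|+\|\eta'\|)\|\zeta\| .
\]
So there are $r_0,\e_0>0$, depending only on $\mu$ and $\nu$, such that $N$ is a contraction of the ball of radius $r_0$. Its unique fixed point satisfies $\|\eta\|\le C\e\le r_0/2$.

The operator $d$ has injective symbol on $\Lambda^4_-$, and for small $r_0$ so does the quasilinear operator $\eta\mapsto d\eta-dQ(\eta)$. Its coefficients are H\"older continuous along our solution. Schauder estimates and bootstrapping then show that $\eta$ is smooth, with bounds on all derivatives which are locally uniform in $(\Omega,\xi)$.

No choices were made, so the construction commutes with diffeomorphisms. To prove continuity, identify the bundles $\Lambda^4_-$ of nearby structures by orthogonal projection. The Hodge decomposition depends continuously on the metric, because the dimension of the space of harmonic forms is constant. Hence the uniform contractions $N$ depend continuously on $(\Omega,\xi)$, and so do their fixed points in $L^{10}_1$. The bounds on higher derivatives upgrade this to continuity in $C^\infty$.
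\end{proof}

In the applications we shall have a closed 4-form $\alpha$ which is close to a $\Spin(7)$ structure, and we shall take $\Omega=\Pi(\alpha)$ and $\xi=\alpha-\Omega$.

\section{Monodromy and periods}\label{sec:4}

\subsection{Transvections in dimension 7}

We recall a classical fact.

\begin{lemma}\label{lem:dense}
If the coordinates of $v\in\RR^2$ are linearly independent over $\QQ$, then the orbit $\SL(2,\ZZ)v$ is dense in $\RR^2$.
\end{lemma}

\begin{proof}
The Euclidean algorithm gives points $(x_k,y_k)$ of the orbit with $y_k\neq0$ and $y_k\to0$. The points $(x_k+ny_k,y_k)$, $n\in\ZZ$, also lie in the orbit, so its closure contains the first axis. Being invariant, the closure contains every line of rational slope through the origin.
\end{proof}

\begin{proposition}\label{prop:G2}
Let $M$ be a compact simply connected 7-manifold and let $\cT_0$ be a component of $\cT(M)$. Let $\delta_1,\delta_2\in H_3(M;\RR)$ and $d_1,d_2\in H^3(M;\RR)$ satisfy
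\[
\la d_i,\delta_i\ra=0,\qquad \la d_1,\delta_2\ra=-\la d_2,\delta_1\ra=\pm1 .
\]
Suppose that there are diffeomorphisms $g_1,g_2$ which preserve $\cT_0$ and act on $H^3(M;\RR)$ by $g_i^*a=a\pm\la a,\delta_i\ra d_i$. Let $\Psi\in\cT_0$.
\begin{enumerate}
\item If $\la[\Psi],\delta_1\ra$ and $\la[\Psi],\delta_2\ra$ are linearly independent over $\QQ$, then the volumes of the points of $\cT_0$ with class $[\Psi]$ are dense in an interval.
\item Suppose that, for some integers $(p,q)\ne(0,0)$,
\[
\la[\Psi],p\delta_1+q\delta_2\ra=0\quad\text{and}\quad[\star\Psi]\cup(pd_1+qd_2)=0 .
\]
Then infinitely many points of $\cT_0$ have the same pair of classes $([\Psi],[\star\Psi])$, and no two of them are related by a diffeomorphism acting trivially on $H^3(M;\RR)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $H^3(M;\RR)=P\oplus P'$, where $P$ is spanned by $d_1,d_2$ and $P'$ is the annihilator of $\delta_1,\delta_2$. Let $\Gamma$ be the group generated by $g_1$ and $g_2$. It acts trivially on $P'$. On $P$ its generators act by an upper and a lower elementary matrix, so $\Gamma$ acts on $P$ as the whole of $\SL(2,\ZZ)$.

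(1) Put $a=[\Psi]$. By Lemma \ref{lem:dense}, the orbit of $a$ is dense in the plane $a+P$. Choose a neighborhood $U\subset\cT_0$ of $\Psi$ which $\pi$ maps diffeomorphically onto a ball, and regard $\Vol$ as a function on $\pi(U)$. A quadratic form of signature $(1,b_3-1)$ cannot vanish on a plane. Hence, by Theorem \ref{thm:local}, $\Vol$ is not constant on the disc $E=\pi(U)\cap(a+P)$, and $\Vol(E)$ is a non-trivial interval.

For each $g\in\Gamma$ with $g^*a\in E$, let $\Psi_g\in U$ be the structure with class $g^*a$. Then $(g^{-1})^*\Psi_g$ lies in $\cT_0$, has class $a$, and has volume $\Vol(g^*a)$. These volumes are dense in $\Vol(E)$.

(2) Put $\delta=p\delta_1+q\delta_2$ and $d=pd_1+qd_2$, so that $\la d,\delta\ra=0$. The map $a\mapsto a+\la a,\delta\ra d$ is trivial on $P'$ and is a non-trivial unipotent integer matrix on $P$. Therefore it equals $g^*$ for some $g\in\Gamma$, and it has infinite order. Clearly $g^*[\Psi]=[\Psi]$. For $b=[\star\Psi]$ and every $a$ we have
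\[
g^*b\cup g^*a=b\cup a=b\cup g^*a,
\]
because $b\cup d=0$. Thus $g^*b=b$, and all the structures $(g^k)^*\Psi$, $k\in\ZZ$, have the same pair of classes. If two of them were related by a diffeomorphism acting trivially on $H^3(M;\RR)$, some isometry of $\Psi$ would act as a non-zero power of $g^*$. This is impossible, since the isometry group is finite.
\end{proof}

\subsection{Reflections in dimension 8}

\begin{proposition}\label{prop:Spin7}
Let $X$ be a compact simply connected 8-manifold with $\hat A(X)=1$, and let $\cT_0$ be a component of $\cT(X)$. Let $\delta\in H_4(X;\RR)$ satisfy $\delta\cdot\delta=2$, and let $d$ be its Poincar\'e dual. Suppose that:
\begin{enumerate}
\item some diffeomorphism $g$ preserves $\cT_0$ and acts on $H^4(X;\RR)$ by $g^*a=a-\la a,\delta\ra d$;
\item the function $f(\Omega)=\la[\Omega],\delta\ra$ is not identically zero on $\cT_0$.
\end{enumerate}
Then there is $\Omega\in\cT_0$ with $[g^*\Omega]=[\Omega]$, such that no diffeomorphism $h$ acting trivially on $H^4(X;\RR)$ satisfies $h^*\Omega=g^*\Omega$.
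\end{proposition}

\begin{proof}
We have $f(g^*\Omega)=-f(\Omega)$, so $f$ takes both signs on the connected manifold $\cT_0$. Hence $f$ has a zero $\Omega$ which lies in the closure of $\{f\neq0\}$. At this point $[g^*\Omega]=[\Omega]$.

Suppose that $h$ exists. Then $k=g\circ h^{-1}$ preserves $\Omega$ and acts on $H^4(X;\RR)$ by the same reflection as $g$. Being an isometry, $k$ has finite order and commutes with the Hodge star. Its $(-1)$-eigenspace $\RR d$ is therefore invariant under $\star$, and $d$ is self-dual because $d\cup d>0$. So $d$ is orthogonal to $H^4_-$, and also to $[\Omega]$ since $f(\Omega)=0$.

By Theorem \ref{thm:local}, $k$ acts trivially on the tangent space of $\cT_0$ at $\Omega$. A diffeomorphism of finite order can be linearized at a fixed point, so $k$ acts trivially near $\Omega$. Thus $f=-f$ near $\Omega$, contrary to the choice of this point.
\end{proof}

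\begin{remark}
Reflections also occur in the monodromy of K3 surfaces. There the period is a triple of classes, so the mirror has codimension 3 and paths can avoid it. For a $\Spin(7)$ structure the mirror is a hyperplane.
\end{remark}

\section{Parallel \texorpdfstring{$\rG_2$}{G2} structures on a twisted connected sum}\label{sec:5}

We now put in a family the twisted connected sum of two blow-ups of $\CP^3$, see \cite{Kov,CHNP}.

\subsection{The building blocks}

Choose orthogonal classes $h_+,h_-$ of square 4 in the K3 lattice, spanning a primitive sublattice. Choose a real class $k$ of square 4 which is orthogonal to $h_\pm$ and to no lattice vector outside their span. No class of square $-2$ is orthogonal to all three. Hence the K3 manifold $S$ has a hyperk\"ahler triple $(\omega_1,\omega_2,\omega_3)$ with classes $(h_+,h_-,k)$. Let $S_\pm$ be the complex surface with K\"ahler form $\omega_\pm$ and holomorphic 2-form $\kappa_\pm$, where
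\[
(\omega_+,\kappa_+)=(\omega_1,\omega_2+i\omega_3),\qquad(\omega_-,\kappa_-)=(\omega_2,\omega_1-i\omega_3).
\]
The Picard group of $S_\pm$ is $\ZZ h_\pm$, so $S_\pm$ is a smooth quartic in $\CP^3$ with hyperplane class $h_\pm$ (see \cite{Huy} for these facts).

Write $S_\pm=\{F=0\}$, let $G$ be a second quartic polynomial, and put
\[
Z=\{F=wG\}\subset\CP^3\times\CP^1,\qquad V=Z\setminus\{w=0\}.
\]
The fiber of $Z$ over $w=0$ is $S_\pm$, and $Z$ is smooth except over the singular points of the curve $\{F=G=0\}$. By adjunction, the pull-back of the 3-form on $\CP^3$ with a simple pole along $S_\pm$ is a holomorphic volume form $\Theta$ on the smooth part of $V$.

Put $w=e^{-t-i\theta}$. A smooth trivialization of the fibration $w$ near $0$, equal to the identity on $S_\pm$, identifies the end of $V$ with $(t_0,\infty)\times S^1\times S$. We multiply $\Theta$ by a constant, independent of $G$, so that it converges at rate $e^{-t}$ to the second of the forms
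\begin{equation}\label{eq:cylinder}
\omega_\infty=dt\wedge d\theta+\omega_\pm,\qquad\Theta_\infty=(d\theta-i\,dt)\wedge\kappa_\pm .
\end{equation}

For $S_-$ we fix a generic $G$ and obtain a smooth threefold $V_-$. For $S_+$ we let $G$ vary.

\begin{lemma}\label{lem:cusp}
There is a holomorphic family of quartics $G_s$, parametrized by a small ball $D\subset\CC^2$, such that $Z_0$ has exactly one singular point. This point lies in $V_0$, and near it the family $Z_s$ is isomorphic to \eqref{eq:A2}.
\end{lemma}

\begin{proof}
Take a point $o\in S_+$, dehomogenize, and choose local coordinates $(x,y,F)$ on $\CP^3$ centered at $o$. Quartics realize every 3-jet at $o$. Consider those whose restriction to $S_+$ has as 3-jet a multiple of $x^3-y^2$. This linear system contains all products of four linear forms vanishing at $o$, so $o$ is its only base point. By Bertini's theorem, a generic member $G_0$ cuts out on $S_+$ a curve whose only singularity is an ordinary cusp at $o$.

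Let $G_s=G_0+s_1G'+s_2G''$, where the restrictions of $G'$ and $G''$ to $S_+$ have 1-jets $x$ and $1$. The restriction $g_s(x,y)$ of $G_s$ is then a miniversal unfolding of the cusp. After holomorphic changes of coordinates and parameters, $g_s=x^3+s_1x+s_2-y^2$.

Now write $G_s=g_s+Fh_s$. The threefold $Z_s$ is smooth along $w=0$. For $w\ne0$ its equation is $uv=g_s$, where $u=F$ and $v=w^{-1}-h_s$. This is \eqref{eq:A2}.
\end{proof}

Shrink $D$ and remove a Milnor ball around the singular point. By Ehresmann's theorem, what remains of the family $Z_s$ is smoothly trivial over the whole of $D$. We choose the trivialization to be the identity on $S_+$ and to preserve $w$ near $S_+$, and we use it to identify the ends of all the $V_s$. For $s\in D\setminus\Sigma$, the threefold $V_s$ is smooth and contains the vanishing cycles $\delta_1,\delta_2$. Their periods
\[
z_j(s)=\int_{\delta_j}\Theta_s
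\]
are multivalued holomorphic functions on $D\setminus\Sigma$.

\begin{lemma}\label{lem:zero}
There are integers $(p,q)\ne(0,0)$ and a closed disc $\Delta$, mapped holomorphically to $D\setminus\Sigma$, on which a branch of $pz_1+qz_2$ has a zero in the interior and none on the boundary.
\end{lemma}

\begin{proof}
Near the singular point, $\Theta_s$ is the product of $dx\wedge dy\wedge du/u$ with a nowhere vanishing holomorphic function of all the variables. Give $x,y,u,v,s_1,s_2$ the weights $2,3,3,3,4,6$, and integrate first over the 2-spheres in the fibers of $x$. As $\lambda\to0$ we obtain, locally uniformly in $s$,
\[
\lambda^{-5}z_j(\lambda^4s_1,\lambda^6s_2)\longrightarrow c\,I_j,\qquad I_j=\int(x^3+s_1x+s_2)^{1/2}\,dx .
\]
Here $c\neq0$, and the integral is taken over the arc which defines $\delta_j$.

Take the cubic to be a translate of $(x^2-\e)(x-1)$, with arcs from $-\sqrt\e$ to $\sqrt\e$ and from $\sqrt\e$ to $1$. As $\e\to0$ with bounded argument,
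\[
I_1=\pm\frac\pi2\,\e+o(\e),\qquad I_2\longrightarrow\pm\int_0^1x\sqrt{x-1}\,dx\ne0 .
\]
So, when $\e$ runs once around a small circle, $I_2$ does not vanish and $I_1/I_2$ takes values on both sides of the real axis. For small $\lambda$ the same holds for $z_1/z_2$. This non-constant holomorphic function of $\e$ therefore takes a real value. By the open mapping theorem it takes a rational value $-q/p$ nearby, and we let $\Delta$ be a small disc around such a point.
\end{proof}

From now on, $B\subset D\setminus\Sigma$ is a compact connected submanifold with boundary which contains the image of $\Delta$ and the two loops of Subsection \ref{subsec:PL}.

\subsection{Asymptotically cylindrical metrics}

Let $C^\infty_\gamma$ denote the tensors which decay like $e^{-\gamma t}$ with all their derivatives. We use the following result of Haskins, Hein and Nordstr\"om \cite[Theorem 4.1]{HHN}. Let $(V,\omega')$ be an exponentially asymptotically cylindrical K\"ahler threefold, let $\gamma>0$ be small, and let $f\in C^\infty_\gamma$ satisfy $\int_V(e^f-1)\omega'^3=0$. Then there is a unique $\varphi\in C^\infty_\gamma$ such that $\omega'+dd^c\varphi$ is positive and $(\omega'+dd^c\varphi)^3=e^f\omega'^3$.

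The next lemma is their construction of Ricci-flat metrics, carried out with parameters.

\begin{lemma}\label{lem:acyl}
There are $\gamma>0$ and K\"ahler forms $\omega_s$ on $V_s$, for $s\in B$, such that $2\,\omega_s^3=3\re\Theta_s\wedge\im\Theta_s$. The forms $\omega_s-\omega_\infty$ and $\Theta_s-\Theta_\infty$ lie in $C^\infty_\gamma$ on the end, and depend smoothly on $s$ in these norms. The same holds for the single threefold $V_-$.
\end{lemma}

\begin{proof}
Let $\omega_{FS}$ be the sum of the Fubini--Study forms of $\CP^3$ and $\CP^1$, each in the hyperplane class. Choose a function $\varphi_0$ on $S_+$ with $\omega_{FS}|_{S_+}+dd^c\varphi_0=\omega_+$, and extend it near $S_+$ by the trivialization. Let $\chi(w)$ be a cut-off function equal to 1 near $0$. If its support is small, then $\omega_{FS}+dd^c(\chi\varphi_0)$ is positive on the fibers of $w$ for every $s\in B$, since a convex combination of K\"ahler forms on $S_+$ is positive. It becomes positive on $Z_s$ after adding a large multiple of the area form of $\CP^1$.

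The form $dt\wedge d\theta$ dominates any such multiple near $w=0$. Hence we can choose an area form $\varpi$ on $\CP^1\setminus\{0\}$, equal to $dt\wedge d\theta$ for large $t$, such that
\[
\omega'_{s,\lambda}=\omega_{FS}+dd^c(\chi\varphi_0)+w^*\varpi+\lambda\,b(t)\,dt\wedge d\theta
\]
is K\"ahler on $V_s$ whenever $|\lambda|\le1$ and $b$ is a compactly supported function with values in $[0,\frac12]$ and support far enough along the end. This form converges to $\omega_\infty$ at rate $e^{-t}$.

The convergent integral
\[
\int_{V_s}\left(2\,(\omega'_{s,\lambda})^3-3\re\Theta_s\wedge\im\Theta_s\right)
\]
is an affine function of $\lambda$, whose slope is a fixed positive multiple of $\int b\,dt$. We take $\int b\,dt$ large. Then, for each $s\in B$, the integral vanishes at a unique $\lambda(s)\in[-1,1]$, which is smooth in $s$. The quoted theorem gives a unique $\varphi_s$ such that $\omega_s=\omega'_{s,\lambda(s)}+dd^c\varphi_s$ solves the equation.

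The linearization of the equation in $\varphi$ is a multiple of the Laplacian. For small $\gamma>0$, this is an isomorphism from the weighted H\"older space $C^{l+2,\alpha}_\gamma$ onto the subspace of $C^{l,\alpha}_\gamma$ of integral zero \cite[Section 2]{HHN}. The implicit function theorem and uniqueness show that $\varphi_s$ is smooth in $s$. As $B$ is compact, one $\gamma$ serves for all $s$. The proof for $V_-$ is the same.
\end{proof}

\subsection{The gluing}

Equip $S^1\times V_s$ and $S^1\times V_-$ with the $\rG_2$ structures \eqref{eq:product}. By \eqref{eq:cylinder}, the first one is asymptotic to
\[
d\vartheta\wedge dt\wedge d\theta+d\vartheta\wedge\omega_1+d\theta\wedge\omega_2+dt\wedge\omega_3 ,
\]
and the second to the same expression with $(\omega_2,\omega_1,-\omega_3)$ in place of $(\omega_1,\omega_2,\omega_3)$. Truncate both manifolds at $t=T+1$, and identify the regions $T<t<T+1$ by
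\[
(\vartheta,t,\theta,x)\longmapsto(\theta,\,2T+1-t,\,\vartheta,\,x).
\]
This map matches the two asymptotic forms. We obtain a fiber bundle over $B$, whose fibers $M_s$ are compact and simply connected \cite{Kov,CHNP}.

\begin{lemma}\label{lem:glue}
For large $T$, the fibers $M_s$ carry a continuous family of parallel $\rG_2$ structures $\Psi_s$. On any compact subset of $S^1\times V_s$, the forms $\Psi_s$ and $\star\Psi_s$ converge to \eqref{eq:product} as $T\to\infty$, uniformly on that set and in $s\in B$.
\end{lemma}

\begin{proof}
Multiply by one more circle. On the two ends, the resulting parallel $\Spin(7)$ structures $\Omega_\pm$ converge exponentially to the same translation-invariant form $\Omega_\infty$. Integrating in $t$ from infinity, we write $\Omega_\pm=\Omega_\infty+d\beta_\pm$ with $\beta_\pm\in C^\infty_\gamma$. Let $\chi(t)$ decrease from 1 to 0 inside the overlap. We put
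\[
\alpha_s=\Omega_\infty+d\left(\chi\beta_++(1-\chi)\beta_-\right)
\]
on the overlap, and $\alpha_s=\Omega_\pm$ elsewhere. This is a closed 4-form on $S^1\times M_s$ which is invariant under the new circle and smooth in $s$.

The structures $\Pi(\alpha_s)$ have curvature and injectivity radius bounds independent of $s$ and $T$. The form $\alpha_s-\Pi(\alpha_s)$ is supported in the overlap, whose volume is bounded, and it is $O(e^{-\gamma T})$ in $C^1$. For large $T$, Proposition \ref{prop:perturb} gives a continuous family of parallel structures at distance $O(e^{-\gamma T})$ in $C^0$. They are invariant under the circle, because the construction commutes with diffeomorphisms. We conclude by Lemma \ref{lem:circle}.
\end{proof}

\begin{theorem}\label{thm:G2}
There are a compact simply connected 7-manifold $M$ and a component $\cT_0$ of $\cT(M)$, consisting of structures with holonomy $\rG_2$, with the following properties.
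\begin{enumerate}
\item For every $\Psi\in\cT_0$ outside a countable union of hypersurfaces, the volumes of the structures in $\cT_0$ with class $[\Psi]$ are dense in an interval. In particular, infinitely many of these structures are pairwise non-isometric.
\item Some fiber of the map $\Psi\mapsto([\Psi],[\star\Psi])$ on $\cT_0$ contains infinitely many structures, no two of which are related by a diffeomorphism acting trivially on $H^3(M;\RR)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ be a fiber of the bundle in Lemma \ref{lem:glue}, and let $\cT_0$ be the component determined by the family $\Psi_s$. Regard $\delta_j$ as a cycle in $\{\mathrm{pt}\}\times V_s\subset M$, and let $d_j\in H^3(M;\RR)$ be the Poincar\'e dual of $S^1\times\delta_j$. Up to one global sign, $\la d_i,\delta_j\ra=\delta_i\cdot\delta_j$. So these classes satisfy the relations in Proposition \ref{prop:G2}.

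Let $A\subset V_s$ be the Milnor fiber. Outside $S^1\times A$ the bundle is trivial. Hence the monodromies $g_1,g_2$ of our two loops are supported in $S^1\times A$, where they are the product of the identity with the monodromy of $A$. We have $H_2(A,\partial A;\RR)=H^4(A;\RR)=0$. So a 3-cycle $c$ of $M$ meets $S^1\times A$ in a relative cycle which is homologous to one in $\{\mathrm{pt}\}\times A$. By Subsection \ref{subsec:PL},
\[
(g_j)_*c=c\pm\la d_j,c\ra\delta_j,\qquad\text{that is,}\qquad g_j^*a=a\pm\la a,\delta_j\ra d_j .
\]
Both diffeomorphisms preserve $\cT_0$, so Proposition \ref{prop:G2} applies.

The classes $\delta_1,\delta_2$ are linearly independent and $\pi$ is a local diffeomorphism. Hence the structures whose periods on $\delta_1,\delta_2$ are rationally dependent form a countable union of hypersurfaces. This proves (1).

For (2), take $p,q$ and $\Delta$ from Lemma \ref{lem:zero}, and put $\delta=p\delta_1+q\delta_2$. By \eqref{eq:product} and Lemma \ref{lem:glue}, the continuous function
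\[
s\longmapsto\int_\delta\Psi_s-\frac{i}{2\pi}\int_{S^1\times\delta}\star\Psi_s
\]
converges uniformly on $\Delta$ to $pz_1+qz_2$ as $T\to\infty$. We may assume that $T$ was chosen large enough for it to have the same non-zero winding number on $\partial\Delta$ as its limit. It then vanishes at some $s\in\Delta$. Transport $\Psi_s$ to $M$ along the path which defines our branch of the periods. The resulting point of $\cT_0$ satisfies the hypotheses of Proposition \ref{prop:G2}(2).
\end{proof}

\begin{remark}
The parallel structures in a class are the critical points of Hitchin's volume functional on the closed $\rG_2$ structures in that class \cite{Hit}. By Theorem \ref{thm:G2}, this functional can have infinitely many critical values. Our structures are joined by paths of parallel structures along which the class varies. We do not know whether they can also be joined by closed $\rG_2$ structures within the fixed class.
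\end{remark}

\section{Parallel \texorpdfstring{$\Spin(7)$}{Spin(7)} structures in dimension 8}\label{sec:6}

\subsection{A circle of Calabi--Yau orbifolds}

Let $W$ be the weighted projective space $\CP^5_{1,1,1,1,4,4}$, with the antiholomorphic involution induced by
\[
\sigma(z_0,\dots,z_5)=(\bar z_1,-\bar z_0,\bar z_3,-\bar z_2,\bar z_5,\bar z_4).
\]
Call a polynomial $P$ of weighted degree 12 \emph{real} if $P\circ\sigma=\overline P$. We consider real polynomials whose part in $z_4,z_5$ alone is $z_4^3+z_5^3$.

Suppose that the affine cone over $Y=\{P=0\}$ is smooth away from the origin. Then $Y$ is a Calabi--Yau orbifold with three singular points $p_1,p_2,p_3$, of type $\CC^4/\ZZ_4$, where it meets the line $z_0=\dots=z_3=0$. These are the only fixed points of $\sigma$ in $Y$. The smooth part of $Y$ is simply connected and $h^{2,0}(Y)=0$, as for the Fermat hypersurface treated in \cite[Section 7]{J99}, of which $Y$ is a deformation. The singularities of $Y/\sigma$ have type $\RR^8/H$, where $H$ is a group of order 8 which contains $-1$ and acts freely on $S^7$.

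We need the following results from \cite[Section 5]{J99}. There are two manifolds $X_1,X_2$ with parallel $\Spin(7)$ structures which are asymptotic to the flat structure $\Omega_0$ on $\RR^8/H$; the difference is $O(r^{-8})$, with the corresponding decay of all derivatives. Replace a neighborhood of each singular point of $Y/\sigma$ by one of them, using $X_2$ at least once. The resulting compact manifold $X$ is simply connected and admits metrics with holonomy $\Spin(7)$. In particular, $\hat A(X)=1$.

Put $q=[1:0:0:0:0:0]$ and $q'=\sigma(q)=[0:1:0:0:0:0]$.

\begin{lemma}\label{lem:node}
There is a real polynomial $P$ as above whose hypersurface has nodes at $q$ and $q'$, and whose affine cone has no other singularities away from the origin.
\end{lemma}

\begin{proof}
Consider the vector space spanned by $z_4^3+z_5^3$ and by the monomials of degree 12 which involve one of $z_0,\dots,z_3$ and vanish at least to second order at $q$ and $q'$. It contains $z_2^{12}$, $z_3^{12}$, $z_0^6z_1^6$ and $z_i^4z_j^2$ for $i\in\{0,1\}$, $j\in\{4,5\}$. Hence its base points are $q,q',p_1,p_2,p_3$.

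By Bertini's theorem, the cone over a generic member is smooth away from these points. It is smooth over each $p_j$ because $z_4^3+z_5^3$ has simple roots. In the chart $z_0=1$, our space contains the square of each of the five coordinates, so a generic member has a node at $q$, and likewise at $q'$. Finally, the space is invariant under $P\mapsto\overline{P\circ\sigma}$, so its real elements are Zariski dense. We take a generic real element and rescale it.
\end{proof}

For small $s\in\CC$, consider the real polynomials
\[
P_s=P+s\,z_0^{12}+\bar s\,z_1^{12},\qquad Y_s=\{P_s=0\}.
\]
In the chart $z_0=1$, the function $P_s$ has a non-degenerate critical point at $q$ with critical value $s$, and no other critical point nearby. The situation at $q'$ is conjugate. So for $s\ne0$ the cone over $Y_s$ is smooth away from the origin. Let $\delta\subset Y_s$ be the vanishing cycle at $q$.

By the orbifold version of Yau's theorem, $Y_s$ has a unique Ricci-flat K\"ahler form $\omega_s$ in the class $c_1(\mathcal O(1))$. Uniqueness gives $\sigma^*\omega_s=-\omega_s$, and the implicit function theorem shows that $\omega_s$ is smooth in $s\neq0$. Let $\Theta_s$ be the residue of the Euler form of $W$ divided by $P_s$. We multiply it by a fixed phase, so that $\sigma^*\Theta_s=\overline\Theta_s$, and by the positive constant $c_s$ which normalizes it. Then
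\[
\Omega_s=\t\frac12\omega_s^2+\re\Theta_s
\]
descends to a parallel $\Spin(7)$ structure on $Y_s/\sigma$.

\begin{lemma}\label{lem:period}
For small $\e>0$, there is $s$ with $|s|=\e$ and $\int_\delta\Omega_s\ne0$.
\end{lemma}

\begin{proof}
The class of $\omega_s$ is restricted from $W$, and $\delta$ lies in a ball in $W$. Hence $\int_\delta\omega_s^2=0$. In Morse coordinates at $q$, the hypersurface is $x_1^2+\dots+x_5^2+s=0$. Rescaling the coordinates by $s^{1/2}$ gives
\[
\int_\delta\Theta_s=c_s\left(c\,s^{3/2}+O(|s|^2)\right),\qquad c\neq0 .
\]
The real part is non-zero for a suitable argument of $s$.
\end{proof}

We fix such an $\e$ and let $B$ be the circle $|s|=\e$.

\subsection{Resolving the family}

Each $p_j$ is represented by a $\sigma$-fixed vector in the slice $z_4z_5=1$. Near this vector, $(z_0,\dots,z_3)$ are coordinates on the intersection of the slice with $\{P_s=0\}$, for all $|s|\le\e$. They give an orbifold chart of $Y_s/\sigma$, in which $H$ is generated by $\sigma$ and multiplication by $i$.

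At the origin of this chart, $\omega_s$ is a Hermitian form whose metric is $H$-invariant, and $\Theta_s$ is a positive multiple of a fixed form. Fix $s_0\in B$. There is a unique complex linear map $A_s$, positive and self-adjoint with respect to $\omega_{s_0}(0)$, such that $A_s^*\omega_s(0)=\omega_{s_0}(0)$. It commutes with $H$, and the normalization gives $A_s^*\Theta_s(0)=\Theta_{s_0}(0)$. We identify $\Omega_{s_0}(0)$ with $\Omega_0$ as in \cite{J99}, and compose with $A_s$. In this way we obtain charts, smooth in $s\in B$, in which $\Omega_s=\Omega_0$ at the origin. Gluing in the spaces $X_1$ or $X_2$ by means of these charts, we get a fiber bundle over $B$ with fiber $X$.

\begin{lemma}\label{lem:resolve}
For small $t>0$, the fibers of this bundle carry a continuous family of parallel $\Spin(7)$ structures $\widetilde\Omega_s$. As $t\to0$, they converge to $\Omega_s$ uniformly on compact subsets of the smooth part of $Y_s/\sigma$.
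\end{lemma}

\begin{proof}
We follow \cite[Section 5]{J99}. Since $-1\in H$, we have $\Omega_s-\Omega_0=O(r^2)$ in our charts. Radial integration gives $\Omega_s=\Omega_0+d\beta_s$, with $\beta_s=O(r^3)$ smooth in $s$. Rescale the metric of the glued-in space by $t^2$. Integrating from infinity, we write its structure as $\Omega_0+d\beta'_t$, with $\beta'_t=O(t^8r^{-7})$. The derivatives of both primitives satisfy the corresponding bounds.

Put $\rho=t^{4/5}$, and let $\chi(r/\rho)$ increase from 0 to 1 inside the annulus $\rho\le r\le2\rho$. On this annulus we set
\[
\alpha_s=\Omega_0+d\left(\chi\beta_s+(1-\chi)\beta'_t\right),
\]
and we extend it by the two given structures. The form $\alpha_s$ is closed and smooth in $s$. The form $\xi=\alpha_s-\Pi(\alpha_s)$ is supported in the annuli, where
\[
|\xi|=O(\rho^2+t^8\rho^{-8})=O(t^{8/5}),\qquad|d\xi|=O(t^{8/5}\rho^{-1}).
\]

Now multiply all 4-forms by $t^{-4}$, which multiplies lengths by $t^{-1}$. The curvature and the injectivity radius then satisfy bounds independent of $s$ and $t$. The annuli have radius $R=t^{-1/5}$, so
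\[
\|\xi\|_{L^2}=O(t^{8/5}R^4)=O(t^{4/5}),\qquad\|d\xi\|_{L^{10}}=O(t^{8/5}R^{-1/5}).
\]
Both tend to zero. We apply Proposition \ref{prop:perturb} and scale back; the $C^0$ estimate is scale-invariant.
\end{proof}

\begin{theorem}\label{thm:Spin7}
There are a compact simply connected 8-manifold $X$ and two structures $\Omega,\Omega'$ with holonomy $\Spin(7)$, lying in the same component of $\cT(X)$, such that $[\Omega]=[\Omega']$ and no diffeomorphism acting trivially on $H^4(X;\RR)$ takes one to the other. In particular, the period map is not injective on that component.
\end{theorem}

\begin{proof}
Let $\cT_0$ be the component determined by the family $\widetilde\Omega_s$, and let $g$ be the monodromy of the bundle over $B$. It preserves $\cT_0$.

Remove from $Y_s$ two Milnor balls around $q$ and $q'$ which are exchanged by $\sigma$. The rest of the family $Y_s/\sigma$ is trivial over the disc $|s|\le\e$, compatibly with the coordinates near the points $p_j$. The loop $A_s$ lies in a convex set of positive maps which commute with $H$, so the gluing data also extend over the disc. The two Milnor fibers are identified in the quotient. Hence $g$ is supported in a single Milnor fiber, where it is the monodromy of a node.

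The orientation of $X$ is the complex one on this Milnor fiber. By Subsection \ref{subsec:PL}, $\delta\cdot\delta=2$ and $g^*a=a-\la a,\delta\ra d$, where $d$ is the Poincar\'e dual of $\delta$. By Lemmas \ref{lem:period} and \ref{lem:resolve}, if $t$ is small then $\int_\delta\widetilde\Omega_s\neq0$ for some $s\in B$. So both hypotheses of Proposition \ref{prop:Spin7} hold. We take the structure $\Omega$ which it provides and put $\Omega'=g^*\Omega$. Both have holonomy $\Spin(7)$, because $X$ is simply connected and $\hat A(X)=1$.
\end{proof}

\begin{remark}
The two structures in Theorem \ref{thm:Spin7} are isometric, by a diffeomorphism which acts non-trivially on cohomology; so are those in Theorem \ref{thm:G2}(2). The existence of cohomologous structures which are not isometric at all is proved here only for $\rG_2$, in Theorem \ref{thm:G2}(1). That argument relies on the openness of the period map, which fails for $\Spin(7)$.
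\end{remark}

\end{document}
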